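\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\begin{document}
\title[Monotone Potentials With Arbitrary Hopping]{Monotone Potentials With a Single Discontinuity Localize for Arbitrary Hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study quasi-periodic operators with arbitrary exponentially decaying hopping whose sampling function increases over its period and then jumps back. On $\Z$, for Lipschitz monotone sampling functions, we prove that there is never any absolutely continuous spectrum, and that Anderson localization holds at every non-zero coupling for almost every frequency and phase. When the sampling function is meromorphic and the jump is a pole, we prove localization at every non-zero coupling on $\Z^d$, for all $d$.

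The proofs use a single-site defect, related to the observation of Damanik and Killip that a discontinuity produces two potentials which differ at only one site.
\end{abstract}

\section{Introduction}

This note concerns the quasi-periodic operators
\begin{equation}\label{H}
[H_\omega\phi](n)=\sum_j a_j\phi(n-j)+\lambda f(\omega+n\alpha)\phi(n)
\end{equation}
acting in $\ell^2(\Z)$. Here $\lambda>0$, $\alpha$ is irrational, and $\omega\in\T=\R/\Z$. The hopping amplitudes decay exponentially and obey $a_{-j}=\overline{a_j}$. The function $f$ has period one and is \textit{Lipschitz monotone}: for some $\gamma>0$,
\begin{equation}\label{mon}
\gamma(y-x)\le f(y)-f(x)\le\gamma^{-1}(y-x)\qquad\text{for }0\le x\le y<1.
\end{equation}
Thus $f$ has exactly one discontinuity per period. The fractional part is the basic example.

For nearest-neighbor hopping, Jitomirskaya and Kachkovskiy \cite{jk} proved that these operators are localized however small $\lambda$ may be. To our knowledge, it has been open whether this survives even the addition of next-nearest-neighbor hopping. We show that it survives any hopping of the kind above. Write $\|x\|$ for the distance from $x\in\R$ to $\Z$.

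\begin{theorem}\label{T1}
Let $f$ be Lipschitz monotone and let $\lambda>0$.

{\rm (a)} For every irrational $\alpha$ and every $\omega$, the spectrum of $H_\omega$ is purely singular.

{\rm (b)} If $\log\|n\alpha\|=o(|n|)$ as $|n|\to\infty$, then for almost every $\omega$, the operator $H_\omega$ has an orthonormal basis of exponentially decaying eigenfunctions.
\end{theorem}

A companion result, Theorem~\ref{T2}, treats lattices of any dimension. Before stating it, let us recall what was known.

For nearest-neighbor hopping, part (a) is a case of the theorem of Damanik and Killip \cite{dk}. They noticed that the two one-sided limits at a discontinuity give potentials that agree on a half-line without being equal. By Kotani theory \cite{k}, the Lyapunov exponent is then positive at almost every energy. This is the input that allows \cite{jk} to reach all couplings; see \cite{jk2,ka} for further results on the nearest-neighbor chain.

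With longer hopping this route is closed. The Kotani theory of \cite{ks} yields determinism only when \textit{all} Lyapunov exponents vanish, and for hopping of infinite range there are no transfer matrices. The extension of Kotani theory in \cite{gjy} concerns particular classes of analytic operators.

Beyond the nearest-neighbor chain, the results known to us for monotone potentials are of two kinds. The Maryland model, in which $f$ is the tangent, can be solved exactly and is localized at all couplings in every dimension \cite{fp,gfp,s}. For other $f$, localization has been proved perturbatively, for large $\lambda$. This began with Bellissard, Lima, and Scoppola \cite{bls}, who treated meromorphic $f$, and continued in \cite{csz,kps}; see also \cite{csw} and its references for power-law hopping. For independent random potentials on $\Z$, localization at all couplings with power-law hopping was obtained recently in \cite{js}.

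Our second theorem shows that the behavior of the Maryland model does not depend on its exact solvability. We say that a $1$-periodic function $f$ is of \textit{Maryland type} if it is meromorphic near $\R$, has simple poles at the integers, and is real and finite with $f'>0$ on $(0,1)$. For $\alpha\in\R^d$, we read \eqref{H} as an operator in $\ell^2(\Z^d)$, with $n\cdot\alpha$ in place of $n\alpha$. It is self-adjoint on the domain of the potential.

\begin{theorem}\label{T2}
Let $d\ge1$, let $f$ be of Maryland type, and let $\lambda>0$. Suppose that $n\cdot\alpha\notin\Z$ for $n\ne0$ and that $\log\|n\cdot\alpha\|=o(|n|)$. Then for every $\omega\notin\Z+\alpha\cdot\Z^d$, the operator $H_\omega$ has an orthonormal basis of eigenfunctions $\{\phi_n\}_{n\in\Z^d}$ with
$$
|\phi_n(m)|\le Ce^{-c|m-n|}.
$$
The constants $C,c>0$ do not depend on $\omega$.
\end{theorem}

\noindent\textit{Remark.} The arithmetic hypotheses hold for all Diophantine frequencies, and so for almost all. Neither theorem restricts the size of the hopping.

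\medskip

Like \cite{dk}, we exploit the discontinuity, but in a setting without $m$-functions. Wrap the potential around a ring whose length is a continued fraction denominator of $\alpha$. A suitable rotation of the ring raises the potential slightly at every site but one, where it falls through the jump. Near that site, the potential and its rotation approximate the two one-sided limits used in \cite{dk}. The defect has rank one, so the eigenvalues on the ring must stay apart. This is incompatible with ballistic motion, because the energies of waves traveling in opposite directions would cross as the boundary condition is twisted. A lemma on determinants then takes over the role of Kotani's theorem. When the jump is infinite, the single-site defect appears as a winding number equal to one, and this can be exploited in any dimension.

Several ingredients have been borrowed. Eigenvalue repulsion and the counting of resonant phases come from \cite{jk}; Lemmas~\ref{gap} and~\ref{arcs} are exact versions adapted to rings. Testing for localization by a real or imaginary twist goes back to \cite{et,hn}. In Theorem~\ref{T2}, the Cayley transform and the cohomological equation are those of the Maryland model, the use of monotonicity at complex phases is in the spirit of \cite{ak}, and the completeness argument follows \cite{jk3}.

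\section{A Short Review of Operator Determinants}

From now on we absorb $\lambda$ into $f$, adjusting $\gamma$. Until Section~\ref{S5}, we are in the setting of Theorem~\ref{T1}. We write $V_\omega(n)=f(\omega+n\alpha)$ and fix $\rho>0$ with $\sum|a_j|e^{2\rho|j|}<\infty$.

The bounded measurable families $B=\{B_\omega\}$ obeying $B_{\omega+\alpha}(m,n)=B_\omega(m+1,n+1)$ form a von Neumann algebra $\mathcal A$ with the trace $\tau(B)=\int B_\omega(0,0)\,d\omega$. We put $\|B\|_2^2=\tau(B^*B)$, which equals $\int\|B_\omega\delta_n\|^2\,d\omega$ for every $n$.

\begin{lemma}[Fuglede--Kadison, Brown; see \cite{br,fk,hs}]\label{brown}
For each $B\in\mathcal A$ there is a probability measure $\nu_B$ on $\{|z|\le\|B\|\}$ such that for all $E\in\C$,
$$
\lim_{\sigma\downarrow0}\tfrac12\,\tau\log\bigl[(B-E)^*(B-E)+\sigma^2\bigr]=\int\log|z-E|\,d\nu_B(z).
$$
It obeys $\int z^k\,d\nu_B=\tau(B^k)$ for $k\ge0$ and $\int|z|^2\,d\nu_B\le\|B\|_2^2$. Moreover, $\nu_{SBS^{-1}}=\nu_B$ for invertible $S\in\mathcal A$.
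\end{lemma}

Since $2(\Im z)^2=|z|^2-\Re z^2$, it follows that
\begin{equation}\label{im}
\int|\Im z|\,d\nu_B(z)\le\bigl\|\tfrac1{2i}(B-B^*)\bigr\|_2 .
\end{equation}
The measure $\nu_H$ is the density of states, that is, the average over $\omega$ of the spectral measure of $\delta_0$.

For $|\eta|\le\rho$, let $H^\eta\in\mathcal A$ be obtained from $H$ by replacing $a_j$ with $a_je^{\eta j}$. Note that $(H^\eta)^*=H^{-\eta}$. Fix $M>\sup_\eta\|H^\eta\|$. For real $E$, define
$$
L(E,\eta,\sigma)=\tfrac12\,\tau\log\bigl[(H^\eta-E)^*(H^\eta-E)+\sigma^2\bigr],
$$
and let $L(E,\eta)$ be its decreasing limit as $\sigma\downarrow0$.

The velocity operator $Q$ is convolution with $-ija_j$, so that $H^\eta=H+i\eta Q+O(\eta^2)$. Let $Q(t)=e^{itH}Qe^{-itH}$. This evolution is unitary for $\|\cdot\|_2$, and we write $\Sigma$ for the spectral measure of $Q$. Thus $\tau(Q\,Q(t))=\int e^{it\xi}\,d\Sigma(\xi)$. An atom of $\Sigma$ at zero signals ballistic motion. We will use the time averages
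$$
B_T=\frac1T\int_{-T}^T\Bigl(1-\frac{|t|}T\Bigr)Q(t)\,dt,\qquad
D_T=iT[H,B_T]=\frac1T\int_{-T}^T\operatorname{sgn}(t)\,Q(t)\,dt .
$$
They correspond to the multipliers $\Phi(T\xi)$ and $iT\xi\,\Phi(T\xi)$, where $\Phi(\xi)=4\xi^{-2}\sin^2(\xi/2)$. By dominated convergence,
\begin{equation}\label{lim}
\|B_T\|_2^2\to\Sigma(\{0\})\quad\text{and}\quad\|D_T\|_2\to0\qquad\text{as }T\to\infty.
\end{equation}

The next lemma is our substitute for Kotani's theorem.

\begin{lemma}\label{flat}
If $\Sigma(\{0\})=0$, then $\int_{-M}^M[L(E,\eta)-L(E,0)]\,dE=o(\eta)$ as $\eta\downarrow0$.
\end{lemma}

\begin{proof}
For $|z|<M$, we have $\int_{-M}^M\log|z-E|\,dE=\pi|\Im z|+\Re h(z)$, where
$$
h(z)=(M+z)\log(M+z)+(M-z)\log(M-z)-2M
$$
is holomorphic. The diagonal entries of $(H^\eta)^k$ do not depend on $\eta$, so neither does $\int h\,d\nu_{H^\eta}$. The integral in the lemma therefore equals $\pi\int|\Im z|\,d\nu_{H^\eta}$.

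Fix $T$ and let $Y=\frac1T\int_{-T}^T(1-|t|/T)\int_0^tQ(s)\,ds\,dt$. Then $i[H,Y]=B_T-Q$, and so
$$
e^{\eta Y}H^\eta e^{-\eta Y}=H+i\eta B_T+O(\eta^2)
$$
in norm. By similarity invariance and \eqref{im}, our integral lies between $0$ and $\pi\eta\|B_T\|_2+O(\eta^2)$. Divide by $\eta$, let $\eta\downarrow0$, and then let $T\to\infty$ using \eqref{lim}.
\end{proof}

We also need the standard expansion in generalized eigenfunctions.

\begin{lemma}[Berezanskii, Shnol; see \cite{h}]\label{shnol}
For every $\omega$, the spectral measures of $H_\omega$ are carried by the set of $E$ for which $H_\omega\psi=E\psi$ has a non-zero polynomially bounded solution.
\end{lemma}

\section{Absence of Ballistic Motion}

Throughout, $q\ge2$ denotes the denominator of a continued fraction convergent $p/q$ of $\alpha$, and $q^+$ is the next denominator. Recall that $|\alpha-p/q|<q^{-2}$, that $\|j\alpha\|\ge1/(2q)$ for $0<j<q$, and that $\|j\alpha\|\ge\|q\alpha\|$ for $0<j<q^+$. For $k\in\R$, define a Hermitian matrix acting on $q$-periodic sequences by
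$$
[K_\omega(k)\phi](n)=\sum_ja_je^{-ijk}\phi(n-j)+V_\omega(n)\phi(n),\qquad0\le n<q.
$$
We denote its eigenvalues by $E_1\le\dots\le E_q$ and abbreviate $K_\omega(0)$ to $K_\omega$. By the min-max principle, if $K'\ge K+g$ as quadratic forms on a subspace of codimension at most $r$, then
\begin{equation}\label{mm}
E_{i+r}(K')\ge E_i(K)+g .
\end{equation}

\begin{lemma}\label{gap}
For all $\omega$ and $k$, consecutive eigenvalues of $K_\omega(k)$ differ by at least $\gamma/(2q)$.
\end{lemma}

\begin{proof}
The numbers $n(\alpha-p/q)$, $0\le n<q$, have a common sign and modulus less than $1/q$. Hence the points $\omega+n\alpha$ have the same cyclic order on $\T$ as the points $np/q$. Choose $s$ with $sp\equiv1\pmod q$. Then the successor of the point with index $n$ has index $n+s\bmod q$, and it is at least $1/(2q)$ away. Exactly one point, with index $n_*$ say, is separated from its successor by the discontinuity of $f$. Thus
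$$
V_\omega(n+s\bmod q)\ge V_\omega(n)+\gamma/(2q)\qquad\text{for all }n\ne n_*.
$$
The hopping commutes with rotations of the ring. So the matrix $K'$ with the rotated potential is unitarily equivalent to $K_\omega(k)$, and the claim follows from \eqref{mm} with $r=1$.
\end{proof}

\begin{lemma}\label{arcs}
Let $E\in\R$ and $\varepsilon>0$. The set of $\omega\in\T$ for which $K_\omega$ has an eigenvalue in $[E-\varepsilon,E+\varepsilon]$ can be covered by $q$ arcs of length $2\varepsilon/\gamma$.
\end{lemma}

\begin{proof}
For $\omega\in\R$, let $J(\omega)=\sum_{n=0}^{q-1}\lfloor\omega+n\alpha\rfloor$. Give $\omega$ the label $i-J(\omega)$ if $|E_i(K_\omega)-E|\le\varepsilon$. In passing from $\omega$ to $\omega'>\omega$, at most $r=J(\omega')-J(\omega)$ sites cross the discontinuity. At all other sites the potential grows by at least $\gamma(\omega'-\omega)$. By \eqref{mm}, points with the same label are therefore within $2\varepsilon/\gamma$ of each other. Adding one to $\omega$ lowers its labels by $q$, so modulo one only $q$ labels are needed.
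\end{proof}

\begin{lemma}\label{drude}
We have $\Sigma(\{0\})=0$.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$ and put $T=\delta q$. Constants $C$ below do not depend on $\delta$, $q$, or $\omega$, and $o(1)$ refers to $q\to\infty$ with $\delta$ fixed. Let $\tilde V$ be the $q$-periodic potential that agrees with $V_\omega$ on $[0,q)$. Define $\tilde B$ and $\tilde D$ like $B_T$ and $D_T$, but using $\tilde V$. For a $q$-periodic operator $B$, let $|B|_q^2=q^{-1}\sum_{n=1}^q\|B\delta_n\|^2$.

We first prove that
\begin{equation}\label{ring}
|\tilde B|_q^2\le C\bigl(q^{-1}+\delta+\delta^{-2}|\tilde D|_q^2\bigr).
\end{equation}
The Bloch fibers of the periodic operator are the matrices $K_\omega(k)$, and those of $Q$ are $\partial_kK_\omega(k)$. Let subscripts denote matrix elements of the fibers in an eigenbasis of $K_\omega(k)$, and let $\langle\cdot\rangle$ be the average over $k$. Then
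$$
|B|_q^2=q^{-1}\Bigl\langle\sum_{j,l}|B_{jl}|^2\Bigr\rangle,\qquad
\tilde B_{jl}=\Phi\bigl(T(E_j-E_l)\bigr)Q_{jl}.
$$
Let $b^2$ be the contribution of the terms $j\ne l$ to $|\tilde B|_q^2$. As $|\tilde D_{jl}|=T|E_j-E_l|\,|\tilde B_{jl}|$, Lemma~\ref{gap} gives $b\le2|\tilde D|_q/(\gamma\delta)$.

The diagonal terms are $\tilde B_{jj}=Q_{jj}=E_j'(k)$. Each $E_j(k)$ is simple, hence smooth, and has period $2\pi/q$. So $E_j'$ vanishes somewhere, and $\max|E_j'|\le2\pi q^{-1}\langle|E_j''|\rangle$. By second-order perturbation theory,
$$
E_j''=(\partial_k^2K_\omega)_{jj}+2\sum_{l\ne j}\frac{|Q_{jl}|^2}{E_j-E_l}.
$$
The terms with $|E_j-E_l|>1/T$ contribute at most $2T\|Q\|^2$. For the others, we use $|Q_{jl}|\le2|\tilde B_{jl}|$ and Lemma~\ref{gap}. This gives
$$
q^{-1}\sum_j\max|E_j'|\le Cq^{-1}(1+T+qb^2).
$$
Since $|E_j'|\le\|Q\|$, we obtain \eqref{ring}.

To return to $H_\omega$, we need a propagation estimate. Let $V,V'$ be potentials bounded by $\|f\|_\infty$, with operators $H,H'$ and evolved velocities $Q(t),Q'(t)$. Suppose $|V-V'|\le\varepsilon$ on $[n-R,n+R]$. Then for $|t|\le T$,
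\begin{equation}\label{LR}
\|(Q(t)-Q'(t))\delta_n\|\le CT\bigl(\varepsilon+e^{CT-\rho R}\bigr).
\end{equation}
Indeed, the difference of the two operators is $i\int_0^te^{isH}[V-V',Q'(t-s)]e^{-isH}\,ds$. The part of $V-V'$ inside the window gives the first term. For the rest, note that $H$, $H'$, and $Q$ are bounded on $\ell^2$ with the weight $e^{\rho|m-n|}$. Hence $V-V'$ is only ever applied to vectors of weighted norm at most $Ce^{CT}$, which gives the second term.

Choose an integer $R=O(T)$ for which the exponential in \eqref{LR} is at most $e^{-T}$. For small $\delta$ and large $q$, we have $2R<q$. Let
$$
\Omega=\{\omega:\|\omega+m\alpha\|>1/q\text{ for }-2R\le m<0\}.
$$
Its complement has measure at most $C\delta$. We compare $\tilde V$ with $V_\omega$ around the $q$ sites $-R\le n<q-R$. If $n\ge R$, the two agree on $[n-R,n+R]$. For the remaining $2R$ sites, they can differ only at $m\in[-2R,0)$, where $\tilde V(m)=f(\omega+m\alpha+q\alpha)$. If $\omega\in\Omega$, this difference is at most $1/(\gamma q)$ by \eqref{mon}. So \eqref{LR} shows that for $\omega\in\Omega$,
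$$
q^{-1}\sum_{n=-R}^{q-R-1}\Bigl(\|(\tilde B-B_{T,\omega})\delta_n\|^2+\|(\tilde D-D_{T,\omega})\delta_n\|^2\Bigr)\le C\delta^3+o(1).
$$
Combine this with \eqref{ring} and integrate over $\Omega$. Off $\Omega$, use $\|B_{T,\omega}\|\le\|Q\|$. The result is
$$
\|B_T\|_2^2\le C\bigl(\delta+\delta^{-2}\|D_T\|_2^2\bigr)+o(1).
$$
By \eqref{lim}, letting $q\to\infty$ gives $\Sigma(\{0\})\le C\delta$, and $\delta$ is arbitrary.
\end{proof}

\section{Singular Spectrum and Localization}

In this section we turn Lemma~\ref{drude} into a resolvent estimate and deduce Theorem~\ref{T1}. Given $\eta\in[0,\rho]$, let $w$ denote multiplication by $e^{\eta\min(n,q-n)}$, $0\le n<q$. Let $\Delta$ be the distance from $E$ to the spectrum of $K_\omega$.

\begin{lemma}\label{res}
The measure $\nu_H$ is absolutely continuous. For Lebesgue almost every $E\in[-M,M]$, there is an $\eta\in(0,\rho]$ such that
\begin{equation}\label{good}
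\min(1,\Delta)\,\|w\phi\|\le e^{\eta q/30}\,\|w(K_\omega-E)\phi\|
\end{equation}
for all sufficiently large $q$, all $\omega$, and all $\phi\in\C^q$.
\end{lemma}

\begin{proof}
Let $s_1\le\dots\le s_q$ be the singular values of $w(K_\omega-E)w^{-1}$, and put $Z=H^\eta-E$. We claim that for continuous $g$,
\begin{equation}\label{weyl}
q^{-1}\sum_jg(s_j^2)\to\tau\bigl(g(Z^*Z)\bigr)\qquad\text{uniformly in }\omega.
\end{equation}
All the operators involved are uniformly bounded, and truncating the hopping changes them little in norm. So we may assume that $g$ is a polynomial and the hopping has finite range. Away from $0$, $q/2$, and $q$, the matrix $w(K_\omega-E)w^{-1}$ coincides with $Z_\omega$ on the first half of the ring and with $Z_\omega^*$ on the second. The diagonal entries of $g(Z_\omega^*Z_\omega)$ and $g(Z_\omega Z_\omega^*)$ are Riemann integrable functions of $\omega+n\alpha$, with equal means because $\tau$ is a trace. Thus \eqref{weyl} follows from uniform equidistribution.

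Taking $\eta=0$ and using Lemma~\ref{gap}, we see that $\nu_H$ has density at most $2/\gamma$. In particular, $L(E,0)$ is finite.

Fix $\sigma\in(0,1)$. Discard an eigenvalue of $K_\omega$ nearest to $E$ and order the others by their distance from $E$. By Lemma~\ref{gap}, the $i$th of these distances is at least $i\gamma/(4q)$. Moreover,
$$
\sum_{i\ge1}\tfrac12\log\Bigl(1+\Bigl(\frac{4q\sigma}{i\gamma}\Bigr)^2\Bigr)\le\frac{2\pi\sigma q}\gamma .
$$
Together with \eqref{weyl} for $\eta=0$, this yields
$$
|\det(K_\omega-E)|\ge\frac\Delta{\Delta+\sigma}\,e^{q[L(E,0)-2\pi\sigma/\gamma-o(1)]}.
$$
Conjugation by $w$ does not change the determinant, so \eqref{weyl} also gives
$$
|\det(K_\omega-E)|=\prod_js_j\le\min(1,s_1/\sigma)\,e^{q[L(E,\eta,\sigma)+o(1)]}.
$$
Hence, uniformly in $\omega$,
\begin{equation}\label{s1}
\min(1,s_1/\sigma)\ge\frac\Delta{\Delta+\sigma}\,e^{-q[L(E,\eta,\sigma)-L(E,0)+2\pi\sigma/\gamma+o(1)]}.
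\end{equation}

By Lemma~\ref{arcs}, for each $q$ there is an $\omega$ with $\Delta\ge\gamma/(4q)$. Using it in \eqref{s1}, and letting $q\to\infty$ and then $\sigma\downarrow0$, we find $L(E,\eta)\ge L(E,0)$. Lemmas~\ref{flat} and~\ref{drude} now show that $[L(E,\eta)-L(E,0)]/\eta\to0$ in $L^1([-M,M])$. So for almost every $E$, we can choose first $\eta$ and then $\sigma$ with
$$
L(E,\eta,\sigma)-L(E,0)+2\pi\sigma/\gamma<\eta/30 .
$$
For large $q$, \eqref{s1} then gives $s_1\ge\min(1,\Delta)e^{-\eta q/30}$, which is \eqref{good}.
\end{proof}

Call the energies provided by Lemma~\ref{res} \textit{good}. Given a good $E$, let $\kappa=\eta/30$, and let $\psi$ be a non-zero polynomially bounded solution of $H_\omega\psi=E\psi$. We say that $m$ is a \textit{peak} of $\psi$ if
$$
|\psi(i)|\le e^{\kappa|i-m|}|\psi(m)|\qquad\text{for all }i\in\Z.
$$
For each $n$, the function $m\mapsto e^{-\kappa|n-m|}|\psi(m)|$ attains its maximum. By the triangle inequality, it does so at a peak. Hence peaks exist, and if there are only finitely many, then $|\psi(n)|\le Ce^{-\kappa|n|}$.

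\begin{lemma}\label{peak}
For all $q$ beyond a threshold independent of $m$ and $n$, the following holds. If $m$ is a peak and $q/5\le n\le4q/5$, then $K_{\omega+(m-n)\alpha}$ has an eigenvalue within $e^{-\eta q/10}$ of $E$.
\end{lemma}

\begin{proof}
By translating and normalizing, we may assume that $m=n$ and $|\psi(n)|=1$. Let $\phi$ be the restriction of $\psi$ to $[0,q)$. For $0\le i<q$,
$$
[(K_\omega-E)\phi](i)=\sum_{j:\ i-j\notin[0,q)}a_j\bigl[\psi(i-j\bmod q)-\psi(i-j)\bigr].
$$
Each bracket is at most $2e^{\kappa(q+|j|)}$ in modulus, and each $j$ in the sum obeys $|j|\ge\min(i,q-i)$. Thus $\|w(K_\omega-E)\phi\|\le C\sqrt q\,e^{\eta q/30}$. On the other hand, $\|w\phi\|\ge e^{\eta q/5}$. By \eqref{good}, $\min(1,\Delta)\le C\sqrt q\,e^{-2\eta q/15}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
For part (a), fix $\omega$. Let $S_{q,m}$ be the $q^{-2}$-neighborhood of the spectrum of $K_{\omega+(m-\lfloor q/2\rfloor)\alpha}$. Its measure is at most $2/q$. By Lemma~\ref{peak}, each good energy with a non-zero polynomially bounded solution lies in the null set $\bigcup_m\liminf_qS_{q,m}$. Almost every energy in $[-M,M]$ is good, so Lemma~\ref{shnol} shows that the spectral measures of $H_\omega$ are singular.

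We turn to part (b). As $\nu_H$ is absolutely continuous, for almost every $\omega$ the spectral measures of all the vectors $\delta_n$ are carried by the good energies. By Lemma~\ref{shnol}, it suffices to show that each solution $\psi$ as above has only finitely many peaks.

If not, there are peaks $m,m'$ with $|m-m'|$ arbitrarily large. Choose $q$ with
$$
3q/5<|m-m'|\le3q^+/5 .
$$
As $n$ ranges over $[q/5,4q/5]$, the numbers $m-n$ and $m'-n$ make up more than $q$ distinct integers $l$. For each of them, $K_{\omega+l\alpha}$ has an eigenvalue within $e^{-\eta q/10}$ of $E$. By Lemma~\ref{arcs}, two of the phases $\omega+l\alpha$ lie in the same arc. So there is a $j$ with
$$
0<j\le\tfrac35(q+q^+)\qquad\text{and}\qquad\|j\alpha\|\le2\gamma^{-1}e^{-\eta q/10}.
$$
If $j<q^+$, then $\|j\alpha\|\ge\|q\alpha\|$. If $j\ge q^+$, then $q^+\le3q/2$ and so $j\le3q/2$. In both cases, the hypothesis on $\alpha$ gives $\|j\alpha\|\ge e^{-o(q)}$, which is a contradiction.
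\end{proof}

\section{Localization in Higher Dimensions}\label{S5}

In the setting of Theorem~\ref{T2}, the potential at each site passes through infinity exactly once as $\omega$ goes around the circle. The Cayley transform
$$
b=\frac{f-i}{f+i}=e^{2\pi i\varphi}
$$
records this as a winding number. The function $\varphi$ is real analytic on all of $\R$, with $\varphi(x+1)=\varphi(x)+1$. It obeys $\varphi'>0$ everywhere, including at the integers, because the poles are simple.

Let $A$ be the hopping operator and $W(\theta)=\sum a_ne^{2\pi in\cdot\theta}$ its symbol. For $E$ in the circle $\bar\R=\R\cup\{\infty\}$, put
$$
c_E(\theta)=\frac{W(\theta)-E-i}{W(\theta)-E+i},\qquad c_\infty\equiv1 ,
$$
and let $C_E$ be the unitary operator with symbol $c_E$. Call $\omega$ \textit{admissible} if $\omega\notin\Z+\alpha\cdot\Z^d$. Since $f=i(1+b)/(1-b)$, for admissible $\omega$ and finite $E$ the equation $H_\omega\psi=E\psi$ is equivalent to
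\begin{equation}\label{cay}
\chi(n)=b(\omega+n\cdot\alpha)\,[C_E\chi](n),\qquad\text{where }\chi=(A-E+i)\psi .
\end{equation}

\begin{lemma}\label{dual}
There are continuous maps $E\mapsto x(E)\in\T$ and $E\mapsto\chi_E\in\ell^2(\Z^d)\setminus\{0\}$ on $\bar\R$ with the following properties. The map $x$ is onto, $\chi_E$ solves the first equation in \eqref{cay} with $\omega=x(E)$, and $|\chi_E(n)|\le Ce^{-c|n|}$ uniformly in $E$.
\end{lemma}

\begin{proof}
Write $b(x)=\sum_l\beta_le^{2\pi ilx}$. For $\theta\in\T^d$, consider the dual operator
$$
[Uu](m)=\sum_l\beta_l\,c_E(\theta+(m+l)\alpha)\,u(m+l),\qquad m\in\Z .
$$
We also deform it, replacing $\varphi(x)$ by $(1-s)x+s\varphi(x)$ and $W$ by $sW$, where $0\le s\le1$. There are $y,c_0>0$ such that for all $s$, the function $b$ is analytic near the strip $|\Im x|\le y$ and
\begin{equation}\label{contr}
|b(x+it)|\le e^{-c_0t},\qquad|b(x-it)|\ge e^{c_0t}\qquad\text{for }x\in\R,\ 0\le t\le y .
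\end{equation}

Let $\mathcal X_\pm$ and $\mathcal X$ be the spaces of sequences $u$ for which $e^{\pm2\pi ym}u(m)$ and $e^{-2\pi y|m|}u(m)$, respectively, are square summable. On $\mathcal X_\pm$, the convolution in $U$ has the symbol $b(x\pm iy)$. So by \eqref{contr}, $U$ is a strict contraction on $\mathcal X_+$ and $U^{-1}$ is a strict contraction on $\mathcal X_-$. This remains true for $\theta$ in a thin complex strip, uniformly in $s$ and $E$. Thus $1-U$ has an inverse $R_\pm$ on $\mathcal X_\pm$.

Let $P$ be the restriction to $m\le0$. It maps $\mathcal X$ into $\mathcal X_+$, while $1-P$ maps $\mathcal X$ into $\mathcal X_-$. Hence $R=R_+P+R_-(1-P)$ is a right inverse of $1-U$ on $\mathcal X$, and
$$
\Pi=1-R(1-U)
$$
is a projection onto the kernel of $1-U$ in $\mathcal X$. It is norm continuous in $(s,E,\theta)$ and holomorphic in $\theta$. At $s=0$, the equation $Uu=u$ reads $u(m+1)=\frac{E-i}{E+i}u(m)$. So $\Pi$ has rank one there, and consequently everywhere.

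At $s=0$, normalize the solution by $u(0)=1$. Applying $\Pi$ successively along a fine partition of $[0,1]$ extends it to a non-vanishing section $u_\theta$ of the kernel, continuous on $[0,1]\times\bar\R\times\T^d$. The shift $[Su](m)=u(m+1)$ maps the kernel at $\theta$ onto the kernel at $\theta+\alpha$. Therefore
$$
Su_\theta=g(\theta)\,u_{\theta+\alpha}
$$
for a continuous non-vanishing function $g$. At $s=0$, we have $g=(E-i)/(E+i)$. So for every $s$, the function $g$ winds once in $E$ and does not wind in any coordinate of $\theta$.

Now set $s=1$. Replace $u_\theta$ by the image under $\Pi$ of a high Fej\'er mean in $\theta$. This leaves the winding numbers unchanged. It makes $u_\theta$ and $g$ holomorphic and non-vanishing in a strip about $\T^d$, and continuous there jointly with $E$. Write $g=e^{2\pi iG}$ with $G$ periodic in $\theta$, and let $x(E)$ be the mean of $G$ over $\T^d$. Then $x(E)$ is continuous and increases by one as $E$ traverses $\R$.

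By the hypothesis on $\alpha$, the equation
$$
G(\theta)-x(E)=h(\theta+\alpha)-h(\theta)
$$
can be solved by Fourier series. The solution with mean zero is holomorphic in a fixed thinner strip and continuous in $E\in\bar\R$. The section $v_\theta=e^{2\pi ih(\theta)}u_\theta$ obeys $Sv_\theta=e^{2\pi ix(E)}v_{\theta+\alpha}$. Hence
$$
v_\theta(m)=e^{2\pi imx(E)}F(\theta+m\alpha),\qquad\text{where }F(\theta)=v_\theta(0)\not\equiv0 .
$$
As $v_\theta$ is bounded in $\mathcal X$, we must have $|\Im x(E)|\le y$.

Let $\chi_E$ be the sequence of Fourier coefficients of $F$. It decays exponentially, uniformly in $E$. The equation $v_\theta(0)=[Uv_\theta](0)$ is the Fourier transform of the first equation in \eqref{cay} with $\omega=x(E)$. Since $C_E$ is unitary and $\chi_E\ne0$, \eqref{contr} forces $x(E)$ to be real. It therefore takes every value modulo one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
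Let $\psi_E$ be the normalization in $\ell^2$ of $(i-E)(A-E+i)^{-1}\chi_E$, interpreted as $\chi_\infty$ when $E=\infty$. The symbol $(i-E)/(W-E+i)$ is holomorphic in a fixed strip and continuous in $E\in\bar\R$. So $\psi_E$ is continuous in $E$, and $|\psi_E(n)|\le Ce^{-c|n|}$ uniformly. The phase $x(\infty)$ is not admissible, since \eqref{cay} with $C_\infty=1$ requires $b=1$ at some site.

Let $\omega$ be admissible, and for each $n\in\Z^d$ choose any $E_n$ with $x(E_n)=\omega+n\cdot\alpha$. Then $E_n$ is finite, and
$$
\phi_n(m)=\psi_{E_n}(m-n)
$$
is an eigenfunction of $H_\omega$ with eigenvalue $E_n$. The values $x(E_n)$ are distinct, so the $E_n$ are distinct and the $\phi_n$ are orthonormal. It remains to show that for a suitable choice,
\begin{equation}\label{pars}
\sum_n|\psi_{E_n}(m-n)|^2=1\qquad\text{for all }m\in\Z^d .
\end{equation}

Take a Borel right inverse $e$ of $x$, and put $E_n=e(\omega+n\cdot\alpha)$. The sum in \eqref{pars} is at most one by Bessel's inequality. Its integral over $\omega$ is $\int_\T\|\psi_{e(t)}\|^2\,dt=1$. So \eqref{pars} holds for almost every $\omega$.

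An arbitrary admissible $\omega$ is a limit of such phases. Pass to a subsequence along which every $E_n$ converges in $\bar\R$. By continuity, the limits obey $x(E_n)=\omega+n\cdot\alpha$. By the uniform decay of $\psi_E$, they also obey \eqref{pars}.
\end{proof}

\noindent\textit{Remark.} Two questions are left open. Monotonicity is essential in Lemma~\ref{gap}, and we do not know whether Theorem~\ref{T1}(a) holds for every discontinuous $f$, as it does for nearest-neighbor hopping. Nor do our arguments cover bounded $f$ when $d\ge2$. There the level spacing in a box is much smaller than the inverse of the time needed to cross it, and the proof of Lemma~\ref{drude} breaks down.

\end{document}
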